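\documentclass[a4paper,twoside,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate,lmodern,microtype}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{Supp}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\renewcommand\epsilon\varepsilon

\theoremstyle{plain}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
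\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\title[Warped spaces and uniform convexity]{Warped spaces, Margulis expanders and proper actions on uniformly convex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the rigidity coming from relative property (T) of semidirect products disappears in uniformly convex Banach spaces. The warped cone of $\SL_2(\ZZ)\curvearrowright\TT^2$ and Margulis's original expanders on $(\ZZ/n\ZZ)^2$ coarsely embed into a uniformly convex space, and $\ZZ^2\rtimes\SL_2(\ZZ)$ acts properly on one. The same graphs are expanders with respect to every UMD space, so uniform convexity and the UMD property differ in the coarse category. We also prove that a connected Lie group acts properly by affine isometries on a uniformly convex space if and only if it has no simple factor of higher rank. The embeddings and the actions come from one general construction for warped spaces, which requires neither an invariant metric nor an invariant measure.
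\end{abstract}

\maketitle

\section{INTRODUCTION}\label{sec:intro}

Warping is a procedure, due to Roe \cite{Roe05}, that turns dynamics into large-scale geometry. An action of a group $\Gamma$ on a metric space $(Y,d)$ defines a warped metric $\delta_\Gamma$, in which every group element moves all points by a bounded amount. When $Y$ is the open cone over a compact $\Gamma$-space $M$, the result is the warped cone $\CO_\Gamma M$. A spectral gap with coefficients in a Banach space $E$ prevents $\CO_\Gamma M$ from coarsely embedding into $E$ \cite{NoS}, and this has made warped cones a rich supply of expanders and superexpanders \cite{Vig,LV,Saw}. Uniformly convex targets are of particular interest, because of their role in the coarse Novikov conjecture \cite{KY}. The problem of comparing them with Hilbert spaces is discussed in \cite{Pis10,MN,LS,BGL}.

Two classical mechanisms produce spectral gaps for Hilbert spaces. One is higher rank. By work of Lafforgue \cite{Laf08}, Oppenheim \cite{Opp}, and de Laat and de la Salle \cite{LS}, it remains effective for all uniformly convex spaces. The other is relative property (T) of semidirect products such as $\ZZ^2\rtimes\SL_2(\ZZ)$. It underlies the usual proof of property (T) for $\SL_3(\RR)$, the spectral gap of $\SL_2(\ZZ)\curvearrowright\TT^2$, and the first explicit expanders, found by Margulis \cite{Mar}. The purpose of this article is to show that this second mechanism works for UMD spaces but fails for uniformly convex ones. For connected Lie groups, higher rank turns out to be the only obstruction that is left.

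\begin{de}
A countable group is \emph{of rank one type} if it is a subgroup of a finite product of hyperbolic groups, or a discrete subgroup of a finite product of connected simple Lie groups with real rank one and finite centre.
\end{de}

Given an action $\Gamma\curvearrowright(Y,d)$, a finite set $S\subseteq\Gamma$ and $r>0$, we measure the failure of freeness by the set
\begin{equation}\label{eq:singular}
Y(S,r)\coloneqq\{y\in Y\mid d(\gamma y,y)\le r\text{ for some }\gamma\in S\smallsetminus\{e\}\}.
\end{equation}
Our first result is a general embedding theorem; see Section~\ref{sec:prelims} for the terminology.

\begin{thmA}\label{thmA:warped}
Let a group $\Gamma$ of rank one type act by Lipschitz maps on a metric space $(Y,d)$. Suppose that $(Y,d)$, and each set $Y(S,r)$ with the restriction of $\delta_\Gamma$, coarsely embed into a Hilbert space. Then $(Y,\delta_\Gamma)$ coarsely embeds into a uniformly convex Banach space.
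\end{thmA}

For the cone over a free action, the sets $Y(S,r)$ are bounded. Together with the known results in higher rank, this gives a dichotomy.

\begin{corA}\label{corA:dichotomy}
The warped cone of a free Lipschitz action of a group of rank one type on a compact Riemannian manifold coarsely embeds into a uniformly convex Banach space.

In particular, let $\Gamma$ be a lattice in a non-compact connected simple Lie group $G$ with finite centre, acting freely and ergodically by volume-preserving diffeomorphisms on a closed Riemannian manifold $M$. Then $\CO_\Gamma M$ coarsely embeds into a uniformly convex Banach space if and only if $G$ has real rank one.
\end{corA}

The closest earlier results are those of Q.~Wang and Z.~Wang \cite{WW} and of Sawicki and Wu \cite{SW}. They construct \emph{fibred} coarse embeddings of warped cones, a weaker and local notion, for actions that are isometric or linearisable in a suitable sense. The main point of Theorem~\ref{thmA:warped} is that the action may distort the metric, which is how relative property (T) enters the local geometry of a warped cone.

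The basic example is the linear action of $\SL_2(\ZZ)$ on $\TT^2=\RR^2/\ZZ^2$. Its discrete counterparts are the \emph{Margulis graphs} $\mathcal M_n$: the Schreier graphs of the affine actions $\ZZ^2\rtimes\SL_2(\ZZ)\curvearrowright(\ZZ/n\ZZ)^2$ with respect to a fixed finite generating set \cite{Mar,GG}.

\begin{thmA}\label{thmA:Margulis}\
\begin{enumerate}[(1)]
\item The warped cone $\CO_{\SL_2(\ZZ)}\TT^2$ coarsely embeds into a uniformly convex Banach space, and the graphs $\mathcal M_n$ embed into that space equi-coarsely. In particular, they are not superexpanders.
\item For every UMD space $E$, the action $\SL_2(\ZZ)\curvearrowright\TT^2$ has a spectral gap with coefficients in $E$, and the graphs $\mathcal M_n$ are $E$-expanders.
\end{enumerate}
\end{thmA}

Pisier showed that a uniformly convex space need not be UMD (see \cite{Pis16}). Theorem~\ref{thmA:Margulis} separates the two classes by a Poincar\'e inequality on explicit graphs of bounded degree. We know of no earlier coarse distinction between them.

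\begin{corA}\label{corA:UMD}
There is a separable uniformly convex Banach space that does not coarsely embed into any UMD space.
\end{corA}

\begin{rmk}\
\begin{enumerate}[(1)]
\item The Cayley graphs of $\SL_k(\ZZ/n\ZZ)$, with $k\ge3$ fixed, are also named after Margulis. Those are superexpanders \cite{Opp}.
\item By Theorem~\ref{thmA:Margulis}, the target in Theorem~\ref{thmA:warped} cannot always be chosen UMD. Some freeness is also necessary, since the superexpanding warped cones of \cite{LV,Saw} can be viewed as warped cones of non-faithful actions of free groups.
\end{enumerate}
\end{rmk}

Our construction respects symmetries, so it also produces group actions. An action of a locally compact group on a Banach space will be called \emph{proper} if it is continuous, by affine isometries, and $\norm{g\cdot0}\to\infty$ as $g$ leaves compact sets.

\begin{thmA}\label{thmA:extension}
Let $G$ be a second countable locally compact group and $H$ an open normal subgroup such that $G/H$ is of rank one type.
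\begin{enumerate}[(1)]
\item If $H$ has the Haagerup property, then $G$ acts properly on a uniformly convex Banach space.
\item Suppose that $G$ is discrete and finitely generated and $H$ is amenable. Let $(G_i)$ be a sequence of normal subgroups of finite index such that each $g\ne e$ lies in only finitely many $G_i$. Then the Cayley graphs of the groups $G/G_i$ embed equi-coarsely into a uniformly convex Banach space.
\end{enumerate}
\end{thmA}

Both parts apply to $\ZZ^2\rtimes\SL_2(\ZZ)$. The first part leads to a converse of the fixed point theorem of \cite{LS}, which had been conjectured by Bader, Furman, Gelander and Monod \cite{BFGM}.

\begin{thmA}\label{thmA:Lie}
A connected Lie group with Lie algebra $\mathfrak g$ acts properly on a uniformly convex Banach space if and only if every simple ideal of $\mathfrak g/\operatorname{rad}\mathfrak g$ has real rank at most one.
\end{thmA}

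For Hilbert spaces, the corresponding classification is in \cite{CCJJV}: the group must be locally a \emph{direct} product of an amenable group and copies of $\mathrm{SO}(n,1)$ and $\mathrm{SU}(n,1)$. Proper actions on $L^p$-spaces were constructed for hyperbolic groups in \cite{Yu} and for simple Lie groups of rank one in \cite{CTV}. In Theorem~\ref{thmA:Lie}, the Levi factor may act on the radical in any way.

\subsection*{Method and related work}
Our starting point is the theorem of de Laat, Vigolo and Winkel \cite{LVW} that describes the Roe algebra of the warped cone of a free Lipschitz action, modulo compact operators, as a crossed product. Geometrically, far from the tip one can separate the directions of the group from those of the cone, although the former twist the latter. We remove the twist by averaging over a long lacunary sequence of scales. At most of these scales, a given finite set of points looks like a subset of a disjoint union of copies of $\Gamma$. This yields almost compatible seminorms on small subsets, and we prove a theorem that glues them into one superreflexive norm.

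The gluing uses Maurey's sampling argument \cite{Pis81} and Beauzamy's observation that real interpolation with a uniformly convex space is uniformly convex \cite{Bea}. The seminorms on $\Gamma$ come from an analytic family of uniformly bounded representations, in the tradition of Pytlik and Szwarc \cite{PS} (compare \cite{Oza}). To obtain it we conjugate a gradient by exponentials of the distance, as in \cite{Laf12}, and take a large exponent, as in \cite{Yu}. We then pass to jets, in the manner of Rochberg's derived spaces \cite{Roc}. The proof of Theorem~\ref{thmA:Margulis}(2) adapts the Fourier-analytic proofs of the scalar spectral gap \cite{GG,Bur}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelims} collects background. The gluing theorem is proved in Section~\ref{sec:gluing}, and the seminorms on groups are built in Section~\ref{sec:supple}. They are combined in Section~\ref{sec:warped} to prove Theorem~\ref{thmA:warped}. Section~\ref{sec:torus} contains the proof of Theorem~\ref{thmA:Margulis}, and Section~\ref{sec:groups} those of Theorems~\ref{thmA:extension} and~\ref{thmA:Lie}.

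\section{PRELIMINARIES: BANACH SPACES AND WARPED SPACES}\label{sec:prelims}

\subsection{Notation and conventions}
Vector spaces are real unless stated otherwise. For a set $V$, we write $\RR^{(V)}$ for the finitely supported functions on $V$, $\one_y$ for the indicator of a point, and $\norm\cdot_p$ for the $\ell^p$-norm. A map $c\colon V\to V'$ induces the linear map $c_*$ given by $c_*\one_y=\one_{c(y)}$. Left translation of functions on a group is denoted by $\lambda_\gamma$.

\subsection{Subquotients of $L^q$}
Let $2\le q<\infty$. An \emph{$\SQ_q$-seminorm} is a seminorm $u\mapsto\norm{Tu}$, where $T$ is a linear map into a quotient of a closed subspace of a real or complex $L^q$-space. This class contains the Hilbertian seminorms and is stable under $\ell^q$-sums and Bochner $L^q$-spaces. Its members have type $2$ with constant at most $\sqrt q$, and satisfy Clarkson's inequality
\begin{equation}\label{eq:Clarkson}
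\norm[\Big]{\frac{x+y}2}^q+\norm[\Big]{\frac{x-y}2}^q\le\frac{\norm x^q+\norm y^q}2 .
\end{equation}

\begin{lem}[Maurey]\label{lem:Maurey}
Let $\abs\cdot$ be an $\SQ_q$-seminorm, and let $x$ be a convex combination of vectors $x_i$ with $\abs{x_i}\le b$. For every $k$ there is an average $x'$ of $k$ of the $x_i$, with repetitions allowed, such that $\abs{x-x'}\le2b\sqrt{q/k}$.
\end{lem}
\begin{proof}
Draw the $k$ vectors independently according to the weights of the convex combination. By symmetrisation and type $2$, the expectation of $\abs{x-x'}$ is at most $2b\sqrt{q/k}$.
\end{proof}

\subsection{Trees and superreflexivity}
A sequence $x_1,\dots,x_{2^m}$ in a seminormed space is an \emph{$(m,\alpha)$-tree} if, for every dyadic block of at least two indices, the averages of the $x_i$ over the two halves of the block are at distance at least $\alpha$.

\begin{lem}\label{lem:no trees}
For all $r\ge2$ and $K\ge1$ there is $m\ge 1$ with the following property. If two seminorms on a vector space both satisfy
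\begin{equation}\label{eq:convex}
\norm[\Big]{\frac{x+y}2}^r+\norm[\Big]{\frac{x-y}2}^r\le\max(\norm x,\norm y)^r,
\end{equation}
then their sum admits no $(m,\frac12)$-tree in its ball of radius $K$.
\end{lem}
\begin{proof}
The $\ell^2$-sum of the two seminorms is within a factor $\sqrt2$ of their sum, and it is uniformly convex with a modulus depending only on $r$ \cite{Day}. Given such a tree, consider the largest $\ell^2$-sum norm of an average over a dyadic block of length $2^j$. When $j$ increases by one, this number is multiplied by at most some $\theta=\theta(r,K)<1$. The last two halves are separated, so $2K\theta^{m-1}\ge1/(2\sqrt2)$. This bounds $m$.
\end{proof}

\begin{lem}\label{lem:superreflexive}
Fix $m\ge1$, and let $(X_j)$ be normed spaces whose closed unit balls contain no $(m,1)$-tree. Then the completion of their $\ell^2$-sum is superreflexive.
\end{lem}
\begin{proof}
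Let $n=2^m$. Given $x_1,\dots,x_n$, put $y_k=\sum_{i\le k}x_i-\sum_{i>k}x_i$ for $1\le k\le n$. Suppose that the $x_i$ lie in the unit ball of $X_j$. If $\norm{y_k}\ge n-\frac12$, a norming functional of $y_k$ is at least $\frac12$ on $x_1,\dots,x_k$ and at most $-\frac12$ on the other $x_i$. As there is no tree, this cannot happen for all $k$. Hence, for arbitrary $x_i\in X_j$ with norms $t_i$,
\[
\sum_k\norm{y_k}^2\le(n-1)\Big(\sum_it_i\Big)^2+\min\Big(\sum_it_i,\ (n-\tfrac12)\max_it_i\Big)^2 .
\]
The right-hand side is strictly smaller than $n^2\sum t_i^2$ unless all $t_i$ vanish. By compactness, there is $\theta=\theta(n)<1$ with $\sum\norm{y_k}^2\le\theta n^2\sum\norm{x_i}^2$. This inequality passes to the completed $\ell^2$-sum, where it gives $\min_k\norm{y_k}\le\sqrt\theta\,n$ for vectors in the unit ball. This property is J-convexity, which implies superreflexivity by a theorem of James; see \cite[Chapter 11]{Pis16}.
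\end{proof}

A superreflexive space has an equivalent uniformly convex norm \cite{Enf}. This norm can be chosen invariant under a given group of linear isometries \cite[Proposition 2.3]{BFGM}. It therefore suffices to construct our embeddings and actions in superreflexive spaces.

\subsection{Coarse embeddings and expanders}
A map $f$ between metric spaces is a \emph{coarse embedding} if $\rho_-(d(y,y'))\le d(f(y),f(y'))\le\rho_+(d(y,y'))$ for some non-decreasing functions $\rho_\pm$ tending to infinity. A family embeds \emph{equi-coarsely} if the same $\rho_\pm$ work for all its members.

Finite connected graphs of bounded degree and size tending to infinity are \emph{$E$-expanders} if there is $c$ such that
\[
\sum_v\norm{f(v)}^2\le c\sum_{v\sim v'}\norm{f(v)-f(v')}^2
\]
for every $E$-valued function $f$ of mean zero on any of the graphs. Such graphs do not embed equi-coarsely into $E$, since most pairs of vertices are far apart. They are \emph{superexpanders} if they are $E$-expanders for all uniformly convex $E$.

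We assemble embeddings in the standard way (compare \cite{DG}).

\begin{lem}\label{lem:assemble}
Let $(Y,d)$ be a metric space, with infinite distances allowed, and let $K\ge1$. For $n\ge1$, let $R_n>0$ and let $f_n$ be a map from $Y$ to the ball of radius $K$ of a Banach space $X_n$. Suppose that $\norm{f_n(y)-f_n(y')}$ is at most $K2^{-n}$ when $d(y,y')<n$, and at least $1/K$ when $R_n\le d(y,y')<\infty$. Then the classes of points at finite distance embed equi-coarsely into the $\ell^2$-sum of the $X_n$.
\end{lem}
\begin{proof}
Choose a point $y_0$ in a class and set $f(y)=(f_n(y)-f_n(y_0))_n$. If $d(y,y')=t$, then $K^{-2}\,\#\{n\mid R_n\le t\}\le\norm{f(y)-f(y')}^2\le K^2(4t+1)$.
\end{proof}

\subsection{Warped spaces}
Fix a proper length function $\ell$ on a countable group $\Gamma$ acting on $(Y,d)$. The \emph{warped metric} $\delta_\Gamma$ is the largest metric with $\delta_\Gamma\le d$ and $\delta_\Gamma(y,\gamma y)\le\ell(\gamma)$. Thus $\delta_\Gamma(y,y')\le\ell(\gamma)+d(\gamma y,y')$. Conversely, if the action is by Lipschitz maps, then for every $r$ there are a finite $F\subseteq\Gamma$ and $R>0$ such that
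\begin{equation}\label{eq:balls}
\delta_\Gamma(y,y')<r\quad\Longrightarrow\quad d(\gamma y,y')\le R\ \text{ for some }\gamma\in F;
\end{equation}
see \cite[Proposition 1.7]{Roe05} and \cite[Section 4.2]{LVW}.

Let $M$ be a compact metric space, rescaled to have diameter at most $2$. Its \emph{open cone} $\CO M$ is $M\times[1,\infty)$ with the metric
\[
d((x,t),(x',t'))=\min(t,t')\,d(x,x')+\abs{t-t'}.
\]
An action on $M$ extends to $\CO M$ by fixing $t$, and $\CO_\Gamma M\coloneqq(\CO M,\delta_\Gamma)$.

\section{GLUING LOCAL SEMINORMS}\label{sec:gluing}

In the next theorem, it is essential that $m$ does not depend on $M$.

\begin{thm}\label{thm:gluing}
For all $q\ge2$ and $C\ge1$ there is $m$ such that, for all $M\ge1$ and $0<\epsilon\le1$, there are an integer $L\ge2$ and $\eta>0$ with the following property.

Let $V$ be a set and $\abs\cdot$ an $\SQ_q$-seminorm on $\RR^{(V)}$ with $\abs u\le\norm u_1$. For each $A\subseteq V$ with $\#A\le L$, let $\CN(A)$ be a non-empty set of $\SQ_q$-seminorms on $\RR^A$. Suppose that all $N\in\CN(A)$ and $N'\in\CN(A')$ satisfy
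\begin{align}
N(u)&\le CN'(u)+\eta\norm u_1&&(u\in\RR^{A\cap A'}),\label{eq:G1}\\
N(u)&\le M\abs u+\eta\norm u_1&&(u\in\RR^{A}).\label{eq:G2}
\end{align}
Then there is a seminorm $\norm\cdot$ on $\RR^{(V)}$ such that:
\begin{enumerate}[(i)]
\item its closed unit ball contains no $(m,1)$-tree;
\item if $\#A\le2$, $N\in\CN(A)$ and $u\in\RR^A$, then
\[
\frac{N(u)}{4C^2}-\epsilon\norm u_1\le\norm u\le N(u)+2\epsilon\norm u_1;
\]
\item $\norm u\le(M+1)(\norm u_1\abs u)^{1/2}$ for all $u$;
\item it is invariant under every permutation of $V$ that preserves $\abs\cdot$ and the system $(\CN(A))_A$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $m$ be given by Lemma~\ref{lem:no trees} for $r=2q$ and $K=6C^2$.

\smallskip\noindent\emph{Step 1: a uniformly convex seminorm whose balls are almost sparse.}
For functions $a,b\colon\RR\to\RR^{(V)}$ that are constant on the members of a finite partition of $\RR$ into intervals, set
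\[
\alpha(a)=\Big(\int e^{-qt}\norm{a(t)}_1^q\,dt\Big)^{1/q},\qquad
\beta(b)=\Big(\int e^{qt}\abs{b(t)}^q\,dt\Big)^{1/q}.
\]
Let $W(u)$ be the infimum of $\max(\alpha(a),\beta(b))$ over all such pairs with $a(t)+b(t)=u$ for every $t$. Translating the variable multiplies $\alpha$ and $\beta$ by reciprocal factors, so $W(u)$ is also the infimum of $(\alpha(a)\beta(b))^{1/2}$. Taking $a=u$ on $[0,\infty)$ and $b=u$ on $(-\infty,0)$, we see that $W$ is a seminorm with
\begin{equation}\label{eq:W}
W(u)\le(\norm u_1\abs u)^{1/2}\le\norm u_1 .
\end{equation}
Suppose that $x=a+b$ and $y=a'+b'$, with $\alpha(a),\alpha(a'),\beta(b),\beta(b')\le1$. Then $W(\frac{x\pm y}2)^2\le\beta(\frac{b\pm b'}2)$. Since $\beta$ satisfies \eqref{eq:Clarkson}, it follows by homogeneity that $W$ satisfies \eqref{eq:convex} with $r=2q$.

We claim that there are $B,k_0\ge1$, depending only on $q,M,\epsilon$, such that every $x$ with $\epsilon W(x)\le1$ has an approximant $x'$ with
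\begin{equation}\label{eq:sparse}
\#\supp x'\le k_0,\qquad\norm{x'}_1\le B,\qquad M\abs{x-x'}\le\tfrac18 .
\end{equation}
Indeed, write $x=a+b$ with $\alpha(a)^q+\beta(b)^q\le(2/\epsilon)^q$. Any interval $[t_0,t_0+1]$ contains a point $t$ with $\norm{a(t)}_1\le2e^{t_0+1}/\epsilon$ and $\abs{b(t)}\le2e^{-t_0}/\epsilon$. Fix $t_0\ge0$ so that the second bound is at most $1/(16M)$, and let $B$ be the first bound. Then $a(t)$ is a convex combination of vectors $\pm B\one_y$, and Lemma~\ref{lem:Maurey} gives $x'$.

We can now fix the remaining constants. Put
\[
s=2^mk_0,\qquad\tau=\min\Big(\epsilon,\frac1{8B}\Big),\qquad\eta=\frac\tau{2C},\qquad L=(k+1)s,
\]
where $k$ is an integer with $2M\sqrt{q/k}\le\tau$.

\smallskip\noindent\emph{Step 2: convexifying the local seminorms.}
Define a seminorm by
\[
p(u)=\inf\Big\{\sum_i\big(N_i(u_i)+\tau\norm{u_i}_1\big)+M\abs v\Big\},
\]
where the infimum is over all finite decompositions $u=\sum_iu_i+v$ with $u_i\in\RR^{A_i}$, $\#A_i\le s$ and $N_i\in\CN(A_i)$. Clearly $p(u)\le M\abs u$. We claim that if $\#A\le s$, $N\in\CN(A)$ and $u\in\RR^A$, then
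\begin{equation}\label{eq:p}
p(u)\le N(u)+\tau\norm u_1\qquad\text{and}\qquad N(u)\le4C^2p(u)+\tau\norm u_1 .
\end{equation}
The first inequality is immediate. For the second, take a decomposition of $u$ with all $u_i\neq0$, and put $c_i=N_i(u_i)+\tau\norm{u_i}_1$ and $c=\sum c_i$. The sum $\sum u_i$ is a convex combination of the vectors $\xi_i=cu_i/c_i$, which satisfy $N_i(\xi_i)\le c$ and $\abs{\xi_i}\le\norm{\xi_i}_1\le c/\tau$. By Lemma~\ref{lem:Maurey}, an average $\xi$ of $k$ of them satisfies $M\abs{\xi-\sum u_i}\le c$. (If there are no $u_i$, take $\xi=0$.)

Let $A'$ be the union of $A$ and the $k$ corresponding sets $A_i$. Then $\#A'\le L$, so we may pick $N'\in\CN(A')$. By \eqref{eq:G1} and \eqref{eq:G2},
\[
N'(\xi)\le Cc+\eta c/\tau,\qquad N'(u-\xi)\le M\abs v+c+\eta(\norm u_1+c/\tau).
\]
Hence $N'(u)\le4C(c+M\abs v)+\eta\norm u_1$. Another application of \eqref{eq:G1} gives $N(u)\le4C^2(c+M\abs v)+2C\eta\norm u_1$, which proves \eqref{eq:p}.

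\smallskip\noindent\emph{Step 3: conclusion.}
Set $\norm u=p(u)+\epsilon W(u)$. Properties (ii) and (iii) follow from \eqref{eq:W}, \eqref{eq:p} and $p\le M\abs\cdot$. Property (iv) holds by construction.

Suppose that $x_1,\dots,x_{2^m}$ is an $(m,1)$-tree in the unit ball. Choose $x_i'$ as in \eqref{eq:sparse}, let $A$ be the union of their supports, and let $N\in\CN(A)$. Then $\#A\le s$ and $p(x_i-x_i')\le\frac18$, so $N(x_i')\le5C^2$ by \eqref{eq:p}. On $\RR^{(V)}\oplus\RR^A$, consider the seminorm $(x,x')\mapsto\epsilon W(x)+N(x')$. Both summands satisfy \eqref{eq:convex} with $r=2q$, and the pairs $(x_i,x_i')$ lie in the ball of radius $6C^2$.

Let $(z,z')$ be the difference of the averages of these pairs over the two halves of a dyadic block. Then $p(z-z')\le\frac14$ and $\tau\norm{z'}_1\le\frac14$, so
\[
1\le\norm z\le\epsilon W(z)+N(z')+\tfrac12 .
\]
The pairs thus form an $(m,\frac12)$-tree, contrary to the choice of $m$.
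\end{proof}

\section{LOCAL SEMINORMS ON GROUPS}\label{sec:supple}

We isolate the only property of groups of rank one type that we shall use.

\begin{de}\label{def:supple}
A countable group $\Gamma$ is \emph{supple} if there are $q\ge2$ and $C\ge1$ with the following property. For every finite $F\subseteq\Gamma$ and $\epsilon>0$, there are an $\SQ_q$-seminorm $\nu$ on $\RR^{(\Gamma)}$ and a finite symmetric set $S\ni e$ such that:
\begin{enumerate}
\item[(S1)] $\nu(\lambda_\gamma u)\le C\nu(u)$ for all $\gamma$ and $u$;
\item[(S2)] $\nu(u+v)^q=\nu(u)^q+\nu(v)^q$ if $x^{-1}y\notin S$ for all $x\in\supp u$, $y\in\supp v$;
\item[(S3)] $\nu(\one_e)=1$, and $\nu(\one_\gamma-\one_e)\le\epsilon$ for all $\gamma\in F$.
\end{enumerate}
\end{de}

These conditions imply
\begin{equation}\label{eq:nu bounds}
C^{-1}\le\nu(\one_x)\le C\qquad\text{and}\qquad\nu(u)\le C\,\#S\,\norm u_q .
\end{equation}
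For the last inequality, colour $\Gamma$ with $\#S$ colours so that $x^{-1}y\notin S$ for distinct $x,y$ of the same colour, and apply (S2) on each colour class.

\subsection{An analytic family of gradients}
Consider a non-elementary hyperbolic group with a Cayley graph of degree at most $\Delta$ and word length $\abs\cdot$. Let $\varrho$ be the Green metric of the simple random walk. It is left-invariant, and there is $\kappa\ge1$ such that, with $b_o(x,y)\coloneqq\varrho(o,x)-\varrho(o,y)$:
\begin{enumerate}
\item[(H1)] $\kappa^{-1}\abs{x^{-1}y}\le\varrho(x,y)\le\kappa\abs{x^{-1}y}$;
\item[(H2)] $\varrho(x,y)+\varrho(y,z)\le\varrho(x,z)+\kappa$ if $y$ lies on a word geodesic from $x$ to $z$;
\item[(H3)] $\abs{b_o(x,y)-b_{o'}(x,y)}\le\kappa e^{-h/\kappa}$ if $x,y$ are adjacent and $y$ is at word distance $h$ from a word geodesic joining $o$ and $o'$.
\end{enumerate}
Here (H2) is Ancona's inequality and (H3) follows from its strong form \cite{Gou}. For all three statements, see \cite[Section 6, in particular Lemma 6.3]{NS}.

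Now let $\Gamma$ be a finite product of such groups, with $\kappa$ and $\Delta$ valid for every factor. Let $\varrho$ be the sum of the metrics of the factors. Fix $q\ge2$ with
\begin{equation}\label{eq:q}
\Delta^{1/q}\le e^{1/(8\kappa^3)},
\end{equation}
and set
\[
D=\Big\{w\in\CC\ \Big|\ \abs{\operatorname{Im}w}<\operatorname{Re}w<\frac1{2\kappa^2}\Big\},\qquad w_0=\frac1{4\kappa^2},\qquad\psi^w(x)=e^{-w\varrho(e,x)} .
\]

\begin{lem}\label{lem:family}
There are $C\ge1$, a countable set $\CE$ with a marked element $*$, an $\CE\times\Gamma$ matrix $\nabla$ and $\CE\times\CE$ matrices $U_\gamma$ $(\gamma\in\Gamma)$, whose entries are holomorphic functions on $D$, such that:
\begin{enumerate}[(a)]
\item the supports of the rows of $\nabla$ have uniformly bounded diameter, those of its columns have uniformly bounded cardinality, and its entries are uniformly bounded near $w_0$;
\item the rows of $U_\gamma$ are finitely supported, $\nabla\lambda_\gamma=U_\gamma\nabla$, and $U_\gamma(w)$ has norm at most $C$ on $\ell^q(\CE)$ for all $w\in D$;
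\item $\nabla(w)\psi^w=\one_*$, and for each $\gamma$ we have $\norm{\nabla(w)\lambda_\gamma\psi^w-\one_*}_q\to0$ as $w\to0$ in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
These properties pass to products by taking tensor products of matrices, because $U\otimes U'=(U\otimes1)(1\otimes U')$ has norm at most $\norm U\norm{U'}$ on $\ell^q$. We may therefore assume that there is one factor. The implied constants below depend only on $\kappa$, $\Delta$ and $q$.

Let $\CE$ consist of $*$ and the ordered pairs of adjacent vertices. For $o\in\Gamma$ and $\varphi\colon\Gamma\to\CC$, define
\[
\nabla_o\varphi(*)=\varphi(o),\qquad\nabla_o\varphi(x,y)=w^{\frac1q-1}\big(\varphi(x)-e^{-wb_o(x,y)}\varphi(y)\big),
\]
and put $\nabla=\nabla_e$. Then (a) and the first part of (c) are clear. The matrices $\nabla_e\lambda_\gamma$ and $\nabla_{\gamma^{-1}}$ differ by a permutation of the rows. For (b), it thus suffices to write $\nabla_{o'}=U\nabla_o$ for arbitrary $o,o'$, with $U$ row-finite, holomorphic and of norm $\lesssim1$.

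Fix a word geodesic $o=x_0,x_1,\dots,x_n=o'$, and let $h(y)$ be the word distance from $y$ to it. By (H1) and (H3),
\begin{equation}\label{eq:difference}
\nabla_{o'}\varphi(x,y)=\nabla_o\varphi(x,y)+\mu(x,y)\varphi(y),\qquad\abs{\mu(x,y)}\lesssim\abs w^{1/q}e^{-h(y)/\kappa},
\end{equation}
where $\mu=w^{1/q-1}(e^{-wb_o}-e^{-wb_{o'}})$. Give each $y\ne o$ a parent $y^-$: let $x_k^-=x_{k-1}$, and if $h(y)>0$ let $y^-$ be a neighbour with $h(y^-)=h(y)-1$. For $a\colon\CE\to\CC$, define $Ia\colon\Gamma\to\CC$ recursively by
\[
Ia(o)=a(*),\qquad Ia(y)=e^{-wb_o(y,y^-)}Ia(y^-)+w^{1-\frac1q}a(y,y^-).
\]
Then $I\nabla_o\varphi=\varphi$. Hence the row-finite holomorphic matrix $U$ given by
\[
Ua(*)=Ia(o'),\qquad Ua(x,y)=a(x,y)+\mu(x,y)Ia(y)
\]
satisfies $U\nabla_o=\nabla_{o'}$. To bound $U$, we must show that
\begin{equation}\label{eq:Hardy}
\abs{Ia(o')}\lesssim\norm a_q\qquad\text{and}\qquad\abs w^{1/q}\norm{e^{-h/\kappa}Ia}_q\lesssim\norm a_q .
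\end{equation}

We start on the geodesic. Put $t=\operatorname{Re}w/\kappa$, which is comparable to $\abs w$. By (H1) and (H2), $b_o(x_k,x_j)\ge(k-j)/\kappa-\kappa$ for $j\le k$. Unfolding the recursion gives
\[
\abs{Ia(x_k)}\lesssim e^{-tk}\abs{a(*)}+t^{1-\frac1q}\sum_{j=1}^ke^{-t(k-j)}\abs{a(x_j,x_{j-1})}.
\]
H\"older's inequality yields the first part of \eqref{eq:Hardy}. Young's inequality yields $(\sum_k\abs{Ia(x_k)}^q)^{1/q}\lesssim t^{-1/q}\norm a_q$.

Let $g(y)=\abs{Ia(y)}$ if $h(y)=0$, and $g(y)=\abs{a(y,y^-)}$ otherwise. As $\abs w\le1$, we have just seen that $\abs w^{1/q}\norm g_q\lesssim\norm a_q$. Write $y^{(i)}$ for the $i$-th ancestor of $y$. Since $\kappa\operatorname{Re}w\le1/(2\kappa)$, the recursion gives
\[
\abs{Ia(y)}\le e^{h(y)/(2\kappa)}\sum_{i=0}^{h(y)}g(y^{(i)}).
\]
A vertex is the $i$-th ancestor of at most $\Delta^i$ vertices. Summing over the level sets of $h$ and using \eqref{eq:q}, we get
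\[
\norm{e^{-h/\kappa}Ia}_q\le\sum_{l\ge0}e^{-l/(2\kappa)}(l+1)\Delta^{l/q}\norm g_q\lesssim\norm g_q .
\]
This proves \eqref{eq:Hardy}, and hence (b).

Finally, apply \eqref{eq:difference} with $o=\gamma$, $o'=e$ and $\varphi=\lambda_\gamma\psi^w$. Since $\nabla_\gamma\varphi=\one_*$ and $\abs\varphi\le1$,
\[
\norm{\nabla\varphi-\one_*}_q\le\abs{e^{-w\varrho(e,\gamma)}-1}+\norm\mu_q .
\]
By \eqref{eq:q}, $\norm\mu_q^q\lesssim(\abs\gamma+1)\abs w$. This proves (c).
\end{proof}

\subsection{Passing to jets}
The function $\psi^w$ is almost invariant when $w$ is near $0$, and it lies in $\ell^q$ when $w$ is near $w_0$. Jets of high order allow us to use both facts at once.

\begin{prop}\label{prop:hyperbolic}
Finite products of non-elementary hyperbolic groups are supple.
\end{prop}
\begin{proof}
Let $\CJ_n$ be the algebra of holomorphic functions on $D$ modulo those that vanish to order at least $n$ at $w_0$. Write $[f]$ for the class of $f$, and set
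\[
\norm\xi_{\CJ_n}=\inf\{\norm f_{L^q(D)}\mid[f]=\xi\},
\]
using area measure on $D$. This is a finite-dimensional quotient of a closed subspace of $L^q(D)$. For holomorphic $f\in L^q(D)$, we have
\begin{equation}\label{eq:jets}
\lim_{n\to\infty}\norm{[f]}_{\CJ_n}=\norm f_{L^q(D)}.
\end{equation}
Indeed, by Montel's theorem a sequence of almost minimal representatives has a locally uniformly convergent subsequence. The limit has the same Taylor series at $w_0$ as $f$, so it equals $f$, and Fatou's lemma gives \eqref{eq:jets}.

By Lemma~\ref{lem:family}(a), the matrix $[\nabla]$ is a bounded operator $\ell^q(\Gamma;\CJ_n)\to\ell^q(\CE;\CJ_n)$. Thus $\hat\nu(\varphi)\coloneqq\norm{[\nabla]\varphi}$ is a continuous $\SQ_q$-seminorm on $\ell^q(\Gamma;\CJ_n)$. If $f=(f_i)_{i\in\CE}$ represents $a\in\ell^q(\CE;\CJ_n)$, then $U_\gamma f$ represents $[U_\gamma]a$, and
\[
\sum_i\norm{(U_\gamma f)_i}_{L^q(D)}^q=\int_D\norm{U_\gamma(w)f(w)}_q^q\le C^q\sum_i\norm{f_i}_{L^q(D)}^q .
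\]
Hence $\hat\nu(\lambda_\gamma\varphi)\le C\hat\nu(\varphi)$, with $C$ independent of $n$.

Let $F$ and $\epsilon$ be given. Take $f(w)=c_Re^{-Rw}$, normalised in $L^q(D)$. As $R\to\infty$, the density $\abs f^q$ concentrates at $0$. The function $\norm{\nabla(w)(\lambda_\gamma\psi^w-\psi^w)}_q$ is at most $C+1$ and tends to $0$ at the origin. So we may fix $R$ such that
\[
\int_D\abs{f(w)}^q\,\norm{\nabla(w)(\lambda_\gamma\psi^w-\psi^w)}_q^q<(\epsilon/2)^q\qquad(\gamma\in F).
\]
By \eqref{eq:jets}, we may then fix $n$ with $\norm{[f]}_{\CJ_n}>\frac12$. Let $\varphi(x)$ be the class of $w\mapsto f(w)\psi^w(x)$. Its norm is at most a constant, independent of $x$, times $(1+\varrho(e,x))^ne^{-w_0\varrho(e,x)}$. Hence $\varphi\in\ell^q(\Gamma;\CJ_n)$ by (H1) and \eqref{eq:q}. By construction,
\[
\hat\nu(\varphi)=\norm{[f]}_{\CJ_n}>\tfrac12\qquad\text{and}\qquad\hat\nu(\lambda_\gamma\varphi-\varphi)<\epsilon/2\quad(\gamma\in F).
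\]
By continuity, these strict inequalities also hold for some finitely supported $\varphi_0$. Define
\[
\nu(u)=\hat\nu\Big(\sum_xu(x)\lambda_x\varphi_0\Big)\Big/\hat\nu(\varphi_0).
\]
Then (S1) and (S3) hold. If $u$ and $v$ have sufficiently distant supports, no row of $\nabla$ meets the supports of both $\sum u(x)\lambda_x\varphi_0$ and $\sum v(x)\lambda_x\varphi_0$. This gives (S2).
\end{proof}

\begin{cor}\label{cor:supple}
Groups of rank one type are supple.
\end{cor}
\begin{proof}
Suppleness passes to subgroups by restriction, and every hyperbolic group is contained in a non-elementary one. This settles subgroups of products of hyperbolic groups.

Let $\Gamma$ be a discrete subgroup of a product $Q$ of rank one simple Lie groups with finite centre. By \cite{Bor}, $Q$ has a cocompact lattice $\Lambda$ that is a product of hyperbolic groups. Identify $\Lambda\backslash Q$, with its invariant probability measure, with a relatively compact Borel fundamental domain $\Omega$. For $x\in\Omega$ and $\gamma\in\Gamma$, write $x\gamma=c_x(\gamma)\,(x\cdot\gamma)$ with $c_x(\gamma)\in\Lambda$ and $x\cdot\gamma\in\Omega$. Then $c_x(e)=e$ and $c_x(\gamma\gamma')=c_x(\gamma)c_{x\cdot\gamma}(\gamma')$.

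Given $F$ and $\epsilon$, take $\nu$ and $S$ for $\Lambda$, the finite set $\Lambda\cap\Omega F\Omega^{-1}$ and $\epsilon$. Put $\nu'(u)^q=\int_\Omega\nu((c_x)_*u)^q\,dx$. This seminorm satisfies (S3). It satisfies (S1) by the cocycle identity and invariance of the measure. Since $c_x(\gamma)^{-1}c_x(\gamma')\in\Omega\gamma^{-1}\gamma'\Omega^{-1}$, it satisfies (S2) with the finite set $\Gamma\cap\Omega^{-1}S\Omega$.
\end{proof}

\section{PROOF OF THEOREM~\ref{thmA:warped}}\label{sec:warped}

To cover non-split extensions later on, we allow actions up to bounded error and keep track of symmetries.

\begin{assumption}\label{ass}
$(Y,d)$ is a metric space, with infinite distances allowed, and $\Gamma$ is a supple group. The following data are given.
\begin{enumerate}[(1)]
\item Maps $y\mapsto\gamma y$ of $Y$ for $\gamma\in\Gamma$, with $ey=y$, such that for all $\gamma,\gamma'\in\Gamma$ and $r>0$,
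\[
\sup_{d(y,y')\le r}d(\gamma y,\gamma y')<\infty,\qquad\sup_yd(\gamma(\gamma'y),(\gamma\gamma')y)<\infty .
\]
\item A group $G$ of isometries of $Y$ commuting with these maps.
\item A family $\CK$ of $G$-invariant real positive definite kernels on $Y$, equal to $1$ on the diagonal. For all $r,\sigma>0$ there are $k\in\CK$ and $r'>r$ such that $k(y,y')\ge1-\sigma$ if $d(y,y')\le r$, and $\abs{k(y,y')}\le\sigma$ if $d(y,y')>r'$.
\end{enumerate}
\end{assumption}

The sets $Y(S,r)$ are still defined by \eqref{eq:singular}, and they are $G$-invariant.

\begin{prop}\label{prop:key}
Under Assumption~\ref{ass}, there are $m$ and $K\ge1$, depending only on $\Gamma$, with the following property. For every finite $F\subseteq\Gamma$ and all $R,\epsilon>0$, there are a finite $S'\subseteq\Gamma$, a number $R'>0$ and a $G$-invariant seminorm $\norm\cdot$ on $\RR^{(V)}$, where $V=Y\smallsetminus Y(S',R')$, whose closed unit ball contains no $(m,1)$-tree and such that, for $y,y'\in V$:
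\begin{enumerate}[(i)]
\item $1/K\le\norm{\one_y}\le K$;
\item $\norm{\one_y-\one_{y'}}\le\epsilon$ if $d(\gamma y,y')\le R$ for some $\gamma\in F$;
\item $\norm{\one_y-t\one_{y'}}\ge1/K$ if $0\le t\le2$ and $d(\gamma y,y')>R'$ for all $\gamma\in S'$;
\item there are $k_1,\dots,k_J\in\CK$ such that $\norm{\one_y-\one_{y'}}\to0$ as $\min_jk_j(y,y')\to1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q,C$ be as in Definition~\ref{def:supple}, let $m$ be as in Theorem~\ref{thm:gluing}, and put
\[
K=16C^3,\qquad\epsilon_1=\min\Big(\frac\epsilon{C+4},\frac1{48C^3}\Big).
\]
Choose $\nu$ and $S$ for $F^{-1}$ and $\epsilon_1$. We may enlarge $S$ so that it contains $F$. Put $M=C\,\#S$, and let $L,\eta$ be given by Theorem~\ref{thm:gluing} for $M$ and $\epsilon_1$. Only now do we choose the number of scales: let $J$ be an integer with
\begin{equation}\label{eq:J}
J\ge2L^2\#S\qquad\text{and}\qquad C\,(L^2\#S/J)^{1/q}\le\eta .
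\end{equation}

\smallskip\noindent\emph{Step 1: the scales.}
There is an \emph{$r$-step} from $y$ to $y'$ with label $\gamma\in S$ if $d(\gamma y,y')\le r$ or $d(y,\gamma^{-1}y')\le r$. The reverse step has label $\gamma^{-1}$. A path with successive labels $\gamma_1,\dots,\gamma_l$ has label $\gamma_l\cdots\gamma_1$. By Assumption~\ref{ass}, we can inductively choose $R=r_1<\dots<r_{J+1}$ and $k_1,\dots,k_J\in\CK$ so that:
\begin{enumerate}[(a)]
\item if a path of at most $2L$ many $r_j$-steps leads from $y$ to $y'$ and has label $\gamma$, then $d(\gamma y,y')\le r_{j+1}$;
\item $k_j(y,y')$ is within $(\eta/M)^2$ of $1$ if $d(y,y')\le r_j$, and within $(\eta/M)^2$ of $0$ if $d(y,y')>r_{j+1}$.
\end{enumerate}
Put $S'=S^{2L}$ and $R'=r_{J+1}$. On $\RR^{(V)}$, define
\[
\abs u_{(j)}^2=\sum_{y,y'}k_j(y,y')u(y)u(y'),\qquad\abs u=\Big(\frac1J\sum_{j=1}^J\abs u_{(j)}^q\Big)^{1/q}.
\]
Then $\abs\cdot$ is a $G$-invariant $\SQ_q$-seminorm with $\abs u\le\norm u_1$.

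Let $A\subseteq V$ with $\#A\le L$. Call $j\in\{1,\dots,J\}$ \emph{clean for $A$} if none of the numbers $d(\gamma y,y')$, for $\gamma\in S$ and $y,y'\in A$, lies in $(r_j,r_{j+1}]$. At most $L^2\#S$ indices are not clean.

\smallskip\noindent\emph{Step 2: charts.}
Let $\Gamma$ act on $\Gamma\times\NN$ by $\gamma\cdot(x,i)=(x\gamma^{-1},i)$. A \emph{$j$-chart} on $A$ is a map $c\colon A\to\Gamma\times\NN$ such that, for all $\gamma\in S$ and $y,y'\in A$,
\begin{equation}\label{eq:chart}
d(\gamma y,y')\le r_j\quad\Longleftrightarrow\quad c(y')=\gamma\cdot c(y).
\end{equation}
We claim that a $j$-chart exists when $j$ is clean for $A$. Let $A_1,A_2,\dots$ be the components of $A$ under $r_j$-steps, and pick $y_i\in A_i$. For $y\in A_i$, choose a path in $A_i$ from $y_i$ to $y$ with fewer than $L$ steps. Let $g_y$ be its label, and set $c(y)=g_y\cdot(e,i)$.

If $d(\gamma y,y')\le r_j$, then $y$ and $y'$ lie in the same $A_i$, and there is a loop at $y_i$ with at most $2L$ steps and label $g_{y'}^{-1}\gamma g_y$. By (a), this element of $S'$ moves $y_i$ by at most $R'$. Since $y_i\in V$, it is trivial, and so $c(y')=\gamma\cdot c(y)$. Conversely, if $c(y')=\gamma\cdot c(y)$, then the path from $y$ to $y'$ through $y_i$ has label $g_{y'}g_y^{-1}=\gamma$. By (a), $d(\gamma y,y')\le r_{j+1}$, and cleanness improves this to $r_j$. This proves the claim.

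For a $j$-chart $c$ and $u\in\RR^A$, put
\[
\nu_c(u)=\Big(\sum_i\nu\big((c_*u)(\cdot,i)\big)^q\Big)^{1/q}.
\]
This is an $\SQ_q$-seminorm with $\nu_c(u)\le C\norm u_1$. Any two $j$-charts $c,c'$ on the same set satisfy
\begin{equation}\label{eq:compare}
\nu_c\le C\nu_{c'}.
\end{equation}
Indeed, by \eqref{eq:chart} and (S2), both $\nu_c(u)^q$ and $\nu_{c'}(u)^q$ split as sums over the components of the set. By \eqref{eq:chart} again, each chart maps a component into one copy of $\Gamma$, and on this component the two charts differ by a left translation. So (S1) applies.

Suppose that $j$ is clean. Taking $\gamma=e$ in \eqref{eq:chart}, we see that $d(y,y')\le r_j$ if $c(y)=c(y')$, and $d(y,y')>r_{j+1}$ otherwise. By (b), $\norm{c_*u}_2^2\le\abs u_{(j)}^2+(\eta/M)^2\norm u_1^2$. Together with \eqref{eq:nu bounds}, this gives
\begin{equation}\label{eq:dominate}
\nu_c(u)\le M\norm{c_*u}_q\le M\norm{c_*u}_2\le M\abs u_{(j)}+\eta\norm u_1 .
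\end{equation}

\smallskip\noindent\emph{Step 3: gluing.}
Let $\CN(A)$ be the set of all seminorms
\[
N(u)=\Big(\frac1J\sum_{j\text{ clean for }A}\nu_{c_j}(u)^q\Big)^{1/q},
\]
where each $c_j$ is a $j$-chart on $A$. This set is non-empty, and the system is $G$-invariant. Condition \eqref{eq:G2} follows from \eqref{eq:dominate}. To check \eqref{eq:G1}, split the sum defining $N$ in two. For indices that are also clean for $A'$, apply \eqref{eq:compare} to the restrictions of the charts to $A\cap A'$. The other indices contribute at most $\eta\norm u_1$, by \eqref{eq:J}.

Theorem~\ref{thm:gluing} now gives a $G$-invariant seminorm without $(m,1)$-trees in its unit ball, and its part (iii) implies (iv). It remains to use its part (ii). Let $N\in\CN(\{y,y'\})$, and recall that at least half of the indices are clean.

In the situation of (ii), every chart sends $y,y'$ to points of the form $(x,i),(x\gamma^{-1},i)$. So $N(\one_y-\one_{y'})\le C\epsilon_1$, and $\norm{\one_y-\one_{y'}}\le(C+4)\epsilon_1\le\epsilon$. In the situation of (iii), \eqref{eq:chart} and (S2) give $\nu_c(\one_y-t\one_{y'})\ge1/C$ for every chart. So $N(\one_y-t\one_{y'})\ge1/(2C)$, and
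\[
\norm{\one_y-t\one_{y'}}\ge\frac1{8C^3}-3\epsilon_1\ge\frac1K .
\]
In the same way, $1/(2C)\le N(\one_y)\le C$ gives (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA:warped}]
Let $\phi$ be a coarse embedding of $(Y,d)$ into a Hilbert space. By Corollary~\ref{cor:supple}, Assumption~\ref{ass} holds with $G$ trivial and the Gaussian kernels $\exp(-t\norm{\phi(y)-\phi(y')}^2)$, $t>0$.

Fix $n\ge1$. Take $F,R$ as in \eqref{eq:balls} for $r=n$, and apply Proposition~\ref{prop:key} with $\epsilon=2^{-n}$. Let $X_n$ be the Banach space defined by the resulting seminorm. Put $\Sigma=Y(S',R')$ and
\[
\theta(y)=\min\big(1,\ \epsilon\,\delta_\Gamma(y,\Sigma)/n\big),
\]
with $\theta=1$ if $\Sigma$ is empty. The set $\{\theta<1\}$ is within bounded $\delta_\Gamma$-distance of $\Sigma$, so it coarsely embeds into a Hilbert space. A Gaussian kernel therefore gives a map $g$ from this set to the unit sphere of a Hilbert space $\mathcal H_n$ such that $\norm{g(y)-g(y')}\le\epsilon$ if $\delta_\Gamma(y,y')<n$, and $\abs{\langle g(y),g(y')\rangle}\le\frac12$ if $\delta_\Gamma(y,y')$ is large. Define
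\[
f_n(y)=\big(\theta(y)\one_y,\ (1-\theta(y))g(y)\big)\in X_n\oplus_2\mathcal H_n,
\]
where a term with coefficient zero is zero.

We have $\norm{f_n(y)}\le K+1$. If $\delta_\Gamma(y,y')<n$, then $\abs{\theta(y)-\theta(y')}\le\epsilon$, and hence $\norm{f_n(y)-f_n(y')}\le(K+3)\epsilon$. If $\delta_\Gamma(y,y')$ is large enough in terms of $n$, then $d(\gamma y,y')>R'$ for all $\gamma\in S'$. In this case, if $\theta(y)\ge\frac12$, the first coordinates of $f_n(y)$ and $f_n(y')$ are at distance at least $1/(2K)$, by parts (i) and (iii) of the proposition. If $\theta(y)<\frac12$, the second coordinates are at distance at least $\frac14$.

By Lemma~\ref{lem:assemble}, $(Y,\delta_\Gamma)$ coarsely embeds into the $\ell^2$-sum of the spaces $X_n\oplus_2\mathcal H_n$. This sum is superreflexive by Lemma~\ref{lem:superreflexive}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corA:dichotomy}]
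If $\iota$ is a smooth embedding of $M$ into a Euclidean space, then $(x,t)\mapsto(t\iota(x),t)$ is a bi-Lipschitz embedding of $\CO M$. By freeness and compactness, $\min_xd(\gamma x,x)>0$ for $\gamma\ne e$. The sets $Y(S,r)$ are thus bounded, and Theorem~\ref{thmA:warped} applies.

If $G$ has higher rank and $E$ is uniformly convex, the representation of $\Gamma$ on $L^2(M;E)$ has a spectral gap \cite[Section 7]{LS}. Its invariant vectors are the constants, by ergodicity. By \cite{NoS}, $\CO_\Gamma M$ does not coarsely embed into $E$.
\end{proof}

\section{THE TORUS AND THE MARGULIS GRAPHS}\label{sec:torus}

In this section, $\Gamma=\SL_2(\ZZ)$, the torus carries its flat metric, and $Y=\CO\TT^2$.

\subsection{The embedding}
The action is not free, so we have to examine the sets $Y(S,r)$. Recall that a space has asymptotic dimension at most $n$ if, for every $\rho$, it is covered by $n+1$ uniformly bounded families, each consisting of sets at mutual distance at least $\rho$. This bound passes to subsets, bounded neighbourhoods and finite unions. Spaces of finite asymptotic dimension coarsely embed into Hilbert space; see \cite[Chapters 9 and 11]{Roe03}.

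\begin{lem}\label{lem:singular}
Each $(Y(S,r),\delta_\Gamma)$ has finite asymptotic dimension.
\end{lem}
\begin{proof}
For $\gamma\ne e$, the fixed set $T_\gamma=\ker(\gamma-1)$ is a proper closed subgroup of $\TT^2$. The map $\gamma-1$ induces an embedding of the compact Lie group $\TT^2/T_\gamma$, so $d(\gamma x,x)\ge c_\gamma d(x,T_\gamma)$ for some $c_\gamma>0$. Hence $Y(S,r)$ lies in a bounded neighbourhood of finitely many cones $\CO T$, where $T=x_0+T_0$, $x_0$ is a torsion point and $T_0$ is a circle subgroup. It suffices to treat one such cone.

The stabiliser of $T$ acts on $T_0$ by $\pm1$, and it permutes the finitely many points of $T$ that have the same order as $x_0$. It thus acts on $T$ through a finite group $\Phi$ of isometries. The quotient $T/\Phi$ is bi-Lipschitz equivalent to a circle or an interval, so $\CO(T/\Phi)$ has asymptotic dimension at most $2$.

Fix $\rho$, and take $F,R$ as in \eqref{eq:balls} for this scale. If $\gamma\in F$ and $\gamma T\ne T$, the closed geodesics $\gamma T$ and $T$ are disjoint or meet transversally. So there are a non-empty finite set $P\subseteq T$ and $c>0$ with $d(\gamma x,T)\ge c\,d(x,P)$ for all such $\gamma$ and all $x\in T$. Let
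\[
Z=\{(x,t)\in\CO T\mid t\,d(x,P)\le R(R+1)/c\}.
\]
This set lies in a bounded neighbourhood of finitely many rays, each isometric to a half-line for $\delta_\Gamma$. It is therefore covered by two uniformly bounded $\rho$-separated families.

Let $y=(x,t)$ and $y'=(x',t')$ lie in $\CO T\smallsetminus Z$, with $\delta_\Gamma(y,y')<\rho$. Choose $\gamma\in F$ with $d(\gamma y,y')\le R$. Then $t\le(R+1)\min(t,t')$, so $t\,d(\gamma x,T)\le R(R+1)$. Since $y\notin Z$, this forces $\gamma T=T$. Thus the images of $y$ and $y'$ in $\CO(T/\Phi)$ are at distance at most $R$.

Cover $\CO(T/\Phi)$ by three uniformly bounded $(R+1)$-separated families. Their preimages in $\CO T\smallsetminus Z$ are $\rho$-separated for $\delta_\Gamma$. They are uniformly $\delta_\Gamma$-bounded because $\Phi$ is finite. Hence five families cover $\CO T$, for every $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA:Margulis}(1)]
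The group $\Gamma$ is hyperbolic, and $\CO\TT^2$ has a bi-Lipschitz embedding into a Euclidean space. By Lemma~\ref{lem:singular}, Theorem~\ref{thmA:warped} applies to $\CO_\Gamma\TT^2$.

Map $\mathcal M_n$ to $\CO_\Gamma\TT^2$ by $v\mapsto(v/n,n)$. These maps are uniformly Lipschitz. If the images of $v,v'$ are at distance less than $r$, then \eqref{eq:balls} gives $v'=\gamma v+a$ with $\gamma\in F$ and $a\in\ZZ^2$ of length at most $R$. This bounds the distance from $v$ to $v'$ in $\mathcal M_n$ in terms of $r$ alone. So the maps are equi-coarse embeddings.
\end{proof}

\subsection{Spectral gap for UMD spaces}
Let $E$ be a UMD space, which we may take to be complex. We use the following facts. The space $L^2(\TT^2;E)$ is superreflexive, and the Riesz projections are bounded on $L^2(\TT;E)$; see \cite[Chapters 4 and 5]{HNVW}. Moreover, by a theorem of James \cite{Jam}, for every superreflexive space and every $B$ there are $c>0$ and $p<\infty$ such that each finite basic sequence $(x_k)$ with basis constant at most $B$ satisfies
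\begin{equation}\label{eq:James}
\norm[\Big]{\sum_kx_k}\ge c\Big(\sum_k\norm{x_k}^p\Big)^{1/p}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmA:Margulis}(2)]
For $g\in\Gamma$, let $\sigma(g)f=f\circ g^{T}$. This is an isometry of $L^2(\TT^2;E)$ that moves Fourier supports by $g$. For $A\subseteq\ZZ^2$, let $P_A$ be the corresponding Fourier projection. Consider the quadrant
\[
Q=\{\xi\in\ZZ^2\mid\xi_1>0,\ \xi_2\ge0\}.
\]
The projection $P_Q$ is a product of Riesz projections in the two variables, so it has finite norm $B$. Each $P_{gQ}=\sigma(g)P_Q\sigma(g)^{-1}$ also has norm $B$, and
\begin{equation}\label{eq:sectors}
\big|\norm{P_{gQ}f}-\norm{P_Qf}\big|\le B\norm{\sigma(g)f-f}.
\end{equation}

For $k\ge0$, let $g_k=\left(\begin{smallmatrix}1&1\\k&k+1\end{smallmatrix}\right)$ and $u_k=\left(\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right)$. Then $g_kQ$ consists of the points of $Q$ with slope in $[k,k+1)$, and $u_kQ=\bigsqcup_{j\ge k}g_jQ$. For any $f$, the non-zero vectors $P_{g_kQ}f$ therefore form a basic sequence with constant at most $B+1$. Its partial sums $P_Qf-P_{u_lQ}f$ have norm at most $2B\norm f$. By \eqref{eq:James}, there is $l$, independent of $f$, such that
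\[
\min_{0\le k<l}\norm{P_{g_kQ}f}\le\tfrac18\norm f .
\]

Let $F$ consist of $g_0,\dots,g_{l-1}$ and the four rotations in $\Gamma$, and put $\omega(f)=\max_{g\in F}\norm{\sigma(g)f-f}$. The four rotated copies of $Q$ partition $\ZZ^2\smallsetminus\{0\}$. If $f$ has mean zero, two applications of \eqref{eq:sectors} give $\norm f\le4(\frac18\norm f+2B\omega(f))$. That is,
\begin{equation}\label{eq:gap}
\norm f\le16B\,\omega(f),
\end{equation}
which is the asserted spectral gap.

Now let $f_0\colon(\ZZ/n\ZZ)^2\to E$ have mean zero, and put $f(x)=f_0(\lfloor nx\rfloor)$, with integer parts taken in each coordinate. If $x=(v+\vartheta)/n$ with $\vartheta\in[0,1)^2$, then $f(g^Tx)=f_0(g^Tv+\lfloor g^T\vartheta\rfloor)$. Hence $\omega(f)\le\max_a\norm{f_0\circ a-f_0}$, where $a$ ranges over a finite subset of $\ZZ^2\rtimes\Gamma$ independent of $n$, and the norm is the normalised $\ell^2$-norm. Writing each $a$ as a word in the generators, we see from \eqref{eq:gap} that the $\mathcal M_n$ are $E$-expanders.
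\end{proof}

\begin{proof}[Proof of Corollary~\ref{corA:UMD}]
Take the closed linear span of the images of the $\mathcal M_n$ in Theorem~\ref{thmA:Margulis}(1). A coarse embedding of this space into a UMD space would contradict part (2).
\end{proof}

\section{EXTENSIONS AND LIE GROUPS}\label{sec:groups}

\begin{proof}[Proof of Theorem~\ref{thmA:extension}]
The group $\Gamma=G/H$ is supple by Corollary~\ref{cor:supple}. Choose a section $s\colon\Gamma\to G$ with $s(e)=e$.

(1) Fix a proper left-invariant metric $d_H$ inducing the topology of $H$. Let $Y=G$, with $d(y,y')=d_H(e,y^{-1}y')$ if $y^{-1}y'\in H$, and $d(y,y')=\infty$ otherwise. Let $G$ act by left translations, and let $\gamma\in\Gamma$ send $y$ to $ys(\gamma)^{-1}$. Conjugation by $s(\gamma)$ is a continuous automorphism of $H$, and $s(\gamma)s(\gamma')s(\gamma\gamma')^{-1}\in H$. So the first two parts of Assumption~\ref{ass} hold.

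By the Haagerup property, there are normalised continuous real positive definite functions $\varphi$ on $H$ that vanish at infinity and converge to $1$ uniformly on compact sets. Extend them by zero to $G$. The kernels $\varphi(y^{-1}y')$ are continuous and verify the third part. All the sets $Y(S,r)$ are empty.

Exhaust $G$ by an increasing sequence of relatively compact open sets $\Omega_n$. A subset of $G$ is relatively compact exactly when it lies within bounded $d$-distance of finitely many points $s(\gamma)^{-1}$. Proposition~\ref{prop:key} therefore gives isometric representations $\pi_n$ of $G$ on Banach spaces $X_n$, with cyclic vectors $\xi_n=\one_e$, such that $\norm{\pi_n(g)\xi_n-\xi_n}$ is at most $2^{-n}$ on $\Omega_n$ and at least $1/K$ outside a compact set. The representations are strongly continuous by part (iv) of the proposition. Thus
\[
b(g)=\big(\pi_n(g)\xi_n-\xi_n\big)_n
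\]
is a continuous proper cocycle with values in the $\ell^2$-sum of the $X_n$. This space is separable, and it is superreflexive by Lemma~\ref{lem:superreflexive}.

(2) Let $Y=\bigsqcup_iG/G_i$, with edges given by left multiplication by the generators. Let $d(y,y')$ be the least word length of an element $h\in H$ with $hy=y'$, or $\infty$ if there is none. Let $\gamma\in\Gamma$ send $y$ to $s(\gamma)y$. For a right F\o lner set $\Phi\subseteq H$, let $\mu_y$ be the image of the uniform probability measure on $\Phi$ under $h\mapsto hy$. With the kernels $\langle\sqrt{\mu_y},\sqrt{\mu_{y'}}\rangle$ and the trivial group of symmetries, Assumption~\ref{ass} holds.

A point of $Y(S',R')$ is fixed by one of finitely many non-trivial elements of $G$. So this set meets only finitely many quotients. Moreover, a set of pairs $(y,y')$ is at uniformly bounded graph distance exactly when $\min_{\gamma\in F}d(\gamma y,y')$ is bounded on it for some finite $F$. For each $n$, apply Proposition~\ref{prop:key} with $\epsilon=2^{-n}$ and with $F,R$ accounting for all pairs at graph distance less than $n$. Let $f_n=0$ on the quotients meeting $Y(S',R')$, which have bounded diameter, and let $f_n(y)=\one_y$ elsewhere. We conclude by Lemma~\ref{lem:assemble}, applied to the graph metric, and Lemma~\ref{lem:superreflexive}.
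\end{proof}

The fixed point theorem \cite[Theorem B]{LS} states that a connected simple Lie group with real rank at least $2$ and finite centre, and each of its lattices, has a fixed point in every continuous affine isometric action on a uniformly convex Banach space. A standard argument extends it to infinite centres.

\begin{lem}\label{lem:centre}
Let $\Lambda$ be a finitely generated group with finite abelianisation, and let $Z$ be a central subgroup. If every affine isometric action of $\Lambda/Z$ on a uniformly convex Banach space has a fixed point, then the same holds for $\Lambda$.
\end{lem}
\begin{proof}
Suppose not. Passing to a rescaled ultralimit, we get an action of $\Lambda$ on a uniformly convex space $X$ without almost fixed points (Gromov's argument; see \cite{Sta}). Let $\pi$ be its linear part and $b$ its cocycle. Let $P$ be the mean ergodic projection onto the $\pi(Z)$-invariant vectors. It commutes with $\pi$, so $Pb$ is a cocycle.

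For $z\in Z$, the identities $Pb(zg)=Pb(gz)$ show that $Pb(z)$ is $\pi(\Lambda)$-invariant. There is an equivariant projection onto the $\pi(\Lambda)$-invariant vectors \cite[Proposition 2.6]{BFGM}. Its composition with $Pb$ is a homomorphism from $\Lambda$ to a vector space, hence zero. So $Pb$ vanishes on $Z$ and defines an action of $\Lambda/Z$ on $PX$. Let $v$ be a fixed point of that action.

Average the points $z\cdot v$ of the original action over F\o lner sets of $Z$. The averages $v_n$ satisfy $g\cdot v_n-v_n\to P(g\cdot v-v)=0$ for every $g\in\Lambda$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA:Lie}]
Let $G$ be the given group. Suppose first that there is no simple factor of higher rank. Let $Q$ be the product of the non-compact simple factors of the adjoint group of $G/\operatorname{Rad}G$. The kernel $H$ of $G\to Q$ is amenable, so it has the Haagerup property. Let $G_0$ be the preimage of a cocompact lattice of $Q$ \cite{Bor}. Then $H$ is open in $G_0$. By the proof of Theorem~\ref{thmA:extension}, $G_0$ acts properly on a separable uniformly convex space $X$.

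The space $G/G_0$ is compact and has an invariant probability measure. Choose a Borel section $\varsigma\colon G/G_0\to G$ with relatively compact image, and put $\alpha(g,x)=\varsigma(x)^{-1}g\,\varsigma(g^{-1}x)\in G_0$. The induced action
\[
(g\cdot f)(x)=\alpha(g,x)\cdot f(g^{-1}x)
\]
is a continuous affine isometric action of $G$ on the uniformly convex space $L^2(G/G_0;X)$. As $g$ leaves compact sets, so does $\alpha(g,x)$, uniformly in $x$. Hence this action is proper.

Conversely, suppose that there is a simple factor of higher rank. By the Levi decomposition, there is a locally injective homomorphism $\widetilde S\to G$, where $\widetilde S$ is simply connected and simple of higher rank. Its image is not relatively compact, because its adjoint action is unbounded. Let $Z$ be the centre of $\widetilde S$, and let $\Lambda$ be the preimage of a cocompact lattice of $\widetilde S/Z$. The group $\widetilde S$ has property (T) \cite[Section 3.5]{BHV}, so its lattice $\Lambda$ is finitely generated with finite abelianisation.

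By \cite[Theorem B]{LS} and Lemma~\ref{lem:centre}, $\Lambda$ fixes a point in every continuous affine isometric action of $G$ on a uniformly convex space. As $\Lambda$ is cocompact in $\widetilde S$, the orbits of $\widetilde S$ are bounded. The action of $G$ is therefore not proper.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFGM} U.~Bader, A.~Furman, T.~Gelander and N.~Monod, \emph{Property (T) and rigidity for actions on Banach spaces}, Acta Math. \textbf{198} (2007), 57--105.

\bibitem{Bea} B.~Beauzamy, \emph{Espaces d'interpolation r\'eels: topologie et g\'eom\'etrie}, Lecture Notes in Math. 666, Springer, 1978.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{Bor} A.~Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem{BGL} B.~M.~Braga, C.~Gartland, G.~Lancien, P.~Motakis, E.~Perneck\'a and Th.~Schlumprecht, \emph{Expanders prevent Property (H)}, arXiv:2609.22416.

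\bibitem{Bur} M.~Burger, \emph{Kazhdan constants for $\SL(3,\ZZ)$}, J. Reine Angew. Math. \textbf{413} (1991), 36--67.

\bibitem{CCJJV} P.-A.~Cherix, M.~Cowling, P.~Jolissaint, P.~Julg and A.~Valette, \emph{Groups with the Haagerup property}, Progr. Math. 197, Birkh\"auser, 2001.

\bibitem{CTV} Y.~de Cornulier, R.~Tessera and A.~Valette, \emph{Isometric group actions on Banach spaces and representations vanishing at infinity}, Transform. Groups \textbf{13} (2008), 125--147.

\bibitem{DG} M.~Dadarlat and E.~Guentner, \emph{Constructions preserving Hilbert space uniform embeddability of discrete groups}, Trans. Amer. Math. Soc. \textbf{355} (2003), 3253--3275.

\bibitem{Day} M.~M.~Day, \emph{Some more uniformly convex spaces}, Bull. Amer. Math. Soc. \textbf{47} (1941), 504--507.

\bibitem{Enf} P.~Enflo, \emph{Banach spaces which can be given an equivalent uniformly convex norm}, Israel J. Math. \textbf{13} (1972), 281--288.

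\bibitem{GG} O.~Gabber and Z.~Galil, \emph{Explicit constructions of linear-sized superconcentrators}, J. Comput. System Sci. \textbf{22} (1981), 407--420.

\bibitem{Gou} S.~Gou\"ezel, \emph{Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. \textbf{27} (2014), 893--928.

\bibitem{HNVW} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach spaces, Vol.~I}, Springer, 2016.

\bibitem{Jam} R.~C.~James, \emph{Super-reflexive spaces with bases}, Pacific J. Math. \textbf{41} (1972), 409--419.

\bibitem{KY} G.~Kasparov and G.~Yu, \emph{The coarse geometric Novikov conjecture and uniform convexity}, Adv. Math. \textbf{206} (2006), 1--56.

\bibitem{LS} T.~de Laat and M.~de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, arXiv:2303.01405.

\bibitem{LV} T.~de Laat and F.~Vigolo, \emph{Superexpanders from group actions on compact manifolds}, Geom. Dedicata \textbf{200} (2019), 287--302.

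\bibitem{LVW} T.~de Laat, F.~Vigolo and J.~Winkel, \emph{Dynamical propagation and Roe algebras of warped spaces}, arXiv:2308.07006.

\bibitem{Laf08} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.

\bibitem{Laf12} V.~Lafforgue, \emph{La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques}, J. Noncommut. Geom. \textbf{6} (2012), 1--197.

\bibitem{Mar} G.~A.~Margulis, \emph{Explicit constructions of expanders}, Problemy Pereda\v{c}i Informacii \textbf{9} (1973), no.~4, 71--80.

\bibitem{MN} M.~Mendel and A.~Naor, \emph{Nonlinear spectral calculus and super-expanders}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{119} (2014), 1--95.

\bibitem{NS} B.~Nica and J.~\v{S}pakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. \textbf{10} (2016), 951--964.

\bibitem{NoS} P.~W.~Nowak and D.~Sawicki, \emph{Warped cones and spectral gaps}, Proc. Amer. Math. Soc. \textbf{145} (2017), 817--823.

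\bibitem{Opp} I.~Oppenheim, \emph{Banach property (T) for $\SL_n(\ZZ)$ and its applications}, Invent. Math. \textbf{234} (2023), 893--930.

\bibitem{Oza} N.~Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. \textbf{2} (2008), 271--280.

\bibitem{Pis81} G.~Pisier, \emph{Remarques sur un r\'esultat non publi\'e de B.~Maurey}, S\'eminaire d'analyse fonctionnelle 1980--1981, Exp.~5, \'Ecole Polytechnique.

\bibitem{Pis10} G.~Pisier, \emph{Complex interpolation between Hilbert, Banach and operator spaces}, Mem. Amer. Math. Soc. \textbf{208} (2010), no.~978.

\bibitem{Pis16} G.~Pisier, \emph{Martingales in Banach spaces}, Cambridge University Press, 2016.

\bibitem{PS} T.~Pytlik and R.~Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. \textbf{157} (1986), 287--309.

\bibitem{Roc} R.~Rochberg, \emph{Higher order estimates in complex interpolation theory}, Pacific J. Math. \textbf{174} (1996), 247--267.

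\bibitem{Roe03} J.~Roe, \emph{Lectures on coarse geometry}, Univ. Lecture Ser. 31, Amer. Math. Soc., 2003.

\bibitem{Roe05} J.~Roe, \emph{Warped cones and property A}, Geom. Topol. \textbf{9} (2005), 163--178.

\bibitem{Saw} D.~Sawicki, \emph{Super-expanders and warped cones}, arXiv:1704.03865.

\bibitem{SW} D.~Sawicki and J.~Wu, \emph{Straightening warped cones}, arXiv:1705.06725.

\bibitem{Sta} Y.~Stalder, \emph{Fixed point properties in the space of marked groups}, in: Limits of graphs in group theory and computer science, EPFL Press, 2009.

\bibitem{Vig} F.~Vigolo, \emph{Measure expanding actions, expanders and warped cones}, arXiv:1610.05837.

\bibitem{WW} Q.~Wang and Z.~Wang, \emph{Warped cones and proper affine isometric actions of discrete groups on Banach spaces}, arXiv:1705.08090.

\bibitem{Yu} G.~Yu, \emph{Hyperbolic groups admit proper affine isometric actions on $\ell^p$-spaces}, Geom. Funct. Anal. \textbf{15} (2005), 1144--1151.

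\end{thebibliography}

\end{document}
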